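\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\renewcommand\P{\mathbf{P}}
\newcommand\E{\mathbf{E}}
\newcommand\C{\mathbf{C}}
\newcommand\I{\mathbf{I}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\eps{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[A short proof of the circular law]{Random matrices: a short proof of the circular law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N_n$ be an $n\times n$ matrix whose entries are independent copies of a complex random variable with mean zero and variance $\sigma^2>0$. The strong circular law says that the eigenvalues of $N_n/(\sigma\sqrt n)$ almost surely become uniformly distributed in the unit disk. Tao and Vu proved it under a $(2+\eta)$-th moment hypothesis, which they later removed.

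We give a short, self-contained proof that needs only finite variance. It uses no Littlewood--Offord theory, no least singular value bound, and no limit theorem for singular values.

The main point is that one only has to bound from below the \emph{maximum} of the characteristic polynomial on a small disk. Such a bound follows from the linear independence of eigenvectors with distinct eigenvalues.
\end{abstract}

\maketitle

\section{Introduction}

Fix a complex random variable $x$ with mean zero and variance $\sigma^2\in(0,\infty)$. For each $n$, fill an $n\times n$ matrix $N_n$ with independent copies of $x$. These matrices live on one probability space, and nothing is assumed about their joint law for different $n$. The \emph{empirical spectral distribution} $\mu_n$ gives mass $1/n$ to each of the eigenvalues $\lambda_1,\dots,\lambda_n$ of $N_n/(\sigma\sqrt n)$, counted with multiplicity. Write $\mu_\infty$ for the uniform probability measure on the unit disk, and put $\mu(s,t):=\mu\{w:\Re w\le s,\ \Im w\le t\}$ for either measure. The \emph{strong circular law} is the assertion that $\mu_n(s,t)\to\mu_\infty(s,t)$ uniformly, with probability one.

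The complex Gaussian case goes back to Ginibre \cite{Gin} and Mehta \cite{Meh}. Girko \cite{Gir} proposed to study the general case through the singular values of $N_n/(\sigma\sqrt n)-zI$, and Bai \cite{Bai} carried this out under density and moment hypotheses. G\"otze and Tikhomirov \cite{GT} and Pan and Zhou \cite{PZ} obtained versions without a density. Tao and Vu \cite[Theorem 1.2]{TV08} proved the strong law whenever $\E|x|^{2+\eta}<\infty$ for some $\eta>0$, and then under finite variance alone \cite{TV10}. See \cite{BC} for a survey.

These proofs have two substantial parts. One analyzes the bulk of the singular values. The other bounds the least singular value from below, and for the strong law the failure probability has to be summable in $n$. In \cite{TV08} this bound comes from inverse Littlewood--Offord theory.

Several simplifications are known. Jain \cite{Jain} derived the least singular value bound from Fourier analysis and a counting theorem. Sah, Sahasrabudhe and Sawhney \cite{SSS} treated sparse matrices by following the singular values as rows and columns are exposed; they obtain convergence in probability, and still use the limit of the bulk. The work closest to ours is that of Han and Song \cite{HS}, who compare the characteristic polynomial directly with its second moment. They allow very general variance profiles, but impose a Dini condition on the law of $x$. That condition excludes every law with an atom, such as a random sign.\footnote{The preprint \cite{BH} proposes another way around the least singular value. Its Step III equates the contribution of the singular values below $\eps$ with that of the eigenvalues within $\eps$ of $z$. These are different quantities for a non-normal matrix, and we have not been able to justify that step.}

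The purpose of this paper is to give an elementary proof of the full result.

\begin{theorem}[Circular law]\label{circular}
Let $x$ be a complex random variable with mean zero and finite non-zero variance. Then, with probability one,
$$\sup_{s,t}|\mu_n(s,t)-\mu_\infty(s,t)|\to0\qquad\text{as }n\to\infty.$$
\end{theorem}

This contains \cite[Theorem 1.2]{TV08}. The proof also covers entries that are not identically distributed (Section \ref{extension-sec}). We do not treat the sparse model or the rate of convergence considered in \cite{TV08}.

As in \cite{HS}, we compare the characteristic polynomial with its second moment. For unshifted determinants, comparisons of this kind appear in \cite{FRZ,CV}. We compute volumes through distances from rows to subspaces, as in \cite{TV06,TV10}, and the plan of first controlling a slightly smaller matrix and then completing it is also used in \cite{SSS}. The passage from local maxima of subharmonic functions to convergence in $L^1$ is a form of Hartogs' lemma \cite[Theorem 4.1.9]{Hor}, familiar from the study of zeros of random polynomials \cite{SZ}. The ingredient that appears to be new is Theorem \ref{onerow}, an anti-concentration inequality for the maximum of the characteristic polynomial on a disk. It takes the place of the least singular value bound. No result from the papers above is assumed in the proof.

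Section \ref{lower-sec} states the lower bound on which the circular law rests, and Section \ref{disk-sec} states the anti-concentration inequality. After two lemmas on distances in Section \ref{dist-sec}, we prove the inequality in Section \ref{eigen-sec} and the lower bound in Section \ref{rows-sec}. Theorem \ref{circular} is deduced in Section \ref{circular-sec}.

\begin{definition}[Notation]
We normalize $\sigma=1$ and set
$$X:=n^{-1/2}N_n,\qquad p(w):=\det(X-wI),\qquad h:=\lfloor n^{1/3}\rfloor .$$
The notation $O(\cdot)$, $o(\cdot)$ refers to $n\to\infty$. Implied constants, and the meaning of ``$n$ large'', may depend on the law of $x$ and on the fixed parameters $z,\eps,\delta,\kappa$. We write $B(z,r)$ for a closed disk, $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, $e_1,\dots,e_n$ for the standard basis of $\C^n$, and $\I(\cdot)$ for an indicator. Rows of matrices are regarded as elements of $\C^n$. Integrals over subsets of $\C$ are with respect to area unless another measure is shown.
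\end{definition}

\section{Lower bound for the characteristic polynomial}\label{lower-sec}

Define
$$U(z):=\begin{cases}(|z|^2-1)/2,&|z|\le1,\\ \log|z|,&|z|\ge1.\end{cases}$$
This function is $C^1$ and $1$-Lipschitz, and $\Delta U=2\pi\mu_\infty$ in the sense of distributions. Since $\Delta(\frac1n\log|p|)=2\pi\mu_n$, our aim is to show that $|p|$ is roughly $e^{nU}$. The following classical computation shows that this is so in mean square; compare \cite{BCG,HS}.

\begin{lemma}[Second moment]\label{second}
For all $n\ge1$ and $z\in\C$,
$$\frac1{3n}\,e^{2nU(z)}\le\E|p(z)|^2\le3n\,e^{2nU(z)}.$$
\end{lemma}

\begin{proof}
Expand $p(z)$ in the entries of $X$. There are $n!/(n-k)!$ monomials of degree $k$, each squarefree and with coefficient $\pm z^{n-k}$. Distinct squarefree monomials are orthogonal, because the entries are independent with mean zero. Hence
$$\E|p(z)|^2=\sum_{k=0}^n\frac{n!}{(n-k)!\,n^k}|z|^{2(n-k)}=\frac{n!}{n^n}\sum_{j=0}^n\frac{(n|z|^2)^j}{j!}.$$
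If $|z|\ge1$, the largest term of the first sum is $|z|^{2n}=e^{2nU(z)}$, and the claim follows. If $|z|\le1$, the last expression equals
$$\frac{n!\,e^n}{n^n}\;\P(Y\le n)\;e^{2nU(z)},$$
where $Y$ is Poisson with mean $n|z|^2\le n$. The first factor lies in $[1,e\sqrt n]$ by Stirling's bounds, and the second lies in $[\frac1{n+1},1]$ by Markov's inequality.
\end{proof}

An upper bound for $|p|$ now comes for free. A lower bound at a prescribed point is much harder. For random signs and $z=0$, it includes the problem of bounding the probability that $N_n$ is singular. We therefore allow the point to move a little.

\begin{theorem}[Local lower bound]\label{lower}
For fixed $z\in\C$ and $\eps>0$,
$$\P\Big(\max_{w\in B(z,1/n)}|p(w)|\le e^{n(U(z)-\eps)}\Big)=O(n^{-2}).$$
\end{theorem}

This says nothing about $p(z)$ itself. Because $\log|p|$ is subharmonic, it is nevertheless enough for the circular law.

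\section{Anti-concentration on a disk}\label{disk-sec}

To see why the maximum helps, freeze all rows of $N_n$ except the $i$-th. Let $v(w)$ be the $i$-th column of the adjugate of $X-wI$. Its coordinates are polynomials in $w$ of degree less than $n$, they do not depend on the $i$-th row, and
\begin{equation}\label{adj}
(X-wI)\,v(w)=p(w)\,e_i .
\end{equation}

Suppose for illustration that the $i$-th row consists of random signs. The equation $p(w)=0$ is one linear condition on this row, with coefficient vector proportional to $v(w)$, and it may well hold with probability $1/2$. Now take $h$ distinct points $w_1,\dots,w_h$ at which $v$ is non-zero. If even one choice of the row makes every $p(w_j)$ vanish, then by \eqref{adj} the $v(w_j)$ are eigenvectors of one matrix, with distinct eigenvalues. They are thus linearly independent. So the $h$ conditions $p(w_j)=0$ are independent, and they hold together with probability at most $2^{-h}$, whatever the frozen rows are.

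The quantitative form of this observation needs very little from the random row.

\begin{definition}[Spread variables]
Let $0<\kappa<1$. A complex random variable is \emph{$\kappa$-spread} if it lies in each closed disk of radius $\kappa$ with probability at most $1-\kappa$.
\end{definition}

Since $x$ is not constant, there are two disjoint closed disks that it visits with positive probability. From now on, fix $\kappa>0$ smaller than both probabilities and smaller than half the distance between the two disks. A disk of radius $\kappa$ misses one of them, so $x$ is $\kappa$-spread. For large $n$, conditioning on $|x|\le n^2$ does not decrease either probability, so the conditioned variable is $\kappa$-spread too.

\begin{theorem}[Anti-concentration on a disk]\label{onerow}
Let $z\in\C$, and let $n$ be large in terms of $z$ and $\kappa$. Let $N$ be an $n\times n$ matrix whose entries have modulus at most $n^2$. Suppose that one row of $N$ has independent $\kappa$-spread entries and that the other rows are deterministic. Then
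$$F:=\max_{w\in B(z,1/n)}|\det(n^{-1/2}N-wI)|^2$$
satisfies
$$\P(F<n^{-20h}\,\E F)\le(1-\kappa)^h .$$
\end{theorem}

We will apply this to the last $h$ rows only. The total loss is then $n^{O(h^2)}=e^{o(n)}$, which is harmless.

\section{Distance to a subspace}\label{dist-sec}

In this section $\Pi$ is an orthogonal projection on $\C^n$ of rank $d\ge1$, the vector $a\in\C^n$ is deterministic, and $\xi=(\xi_1,\dots,\xi_n)$ has independent coordinates. The first lemma is a robust version of an observation of Odlyzko \cite{Odl}.

\begin{lemma}[Small ball bound]\label{small}
If every $\xi_j$ is $\kappa$-spread, then
$$\P\big(|\Pi(\xi+a)|\le\kappa/\sqrt n\big)\le(1-\kappa)^d .$$
\end{lemma}

\begin{proof}
Take an $n\times d$ matrix $Q$ whose columns form a basis of the range of $\Pi$. Choose a set $J$ of $d$ rows for which the square submatrix $Q_J$ has the largest determinant in modulus. The columns $y_j$, $j\in J$, of $QQ_J^{-1}$ lie in the range of $\Pi$, and $y_j$ agrees with $e_j$ on $J$. By Cramer's rule, all coordinates of $y_j$ have modulus at most $1$, so $|y_j|\le\sqrt n$. On the event in question,
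$$|\langle\xi+a,y_j\rangle|=|\langle\Pi(\xi+a),y_j\rangle|\le\kappa\qquad(j\in J).$$
Once the coordinates of $\xi$ outside $J$ are fixed, this confines each of the $d$ independent variables $\xi_j$, $j\in J$, to a fixed disk of radius $\kappa$.
\end{proof}

\begin{lemma}[Lower tail]\label{tail}
If the $\xi_j$ are copies of $x$, then $S:=\E|\Pi(\xi+a)|^2$ equals $d+|\Pi a|^2$. For fixed $0<\delta<1$ we have, uniformly in $\Pi$ and $a$,
$$\P\big(|\Pi(\xi+a)|^2<(1-\delta)S\big)=O(1/d).$$
\end{lemma}

\begin{proof}
We have $0\le\Pi_{jj}\le1$ and $\sum_j\Pi_{jj}=\sum_{j,k}|\Pi_{jk}|^2=d$. The formula for $S$ follows from
$$|\Pi(\xi+a)|^2=|\Pi a|^2+2\Re\langle\xi,\Pi a\rangle+\sum_{j<k}2\Re(\Pi_{jk}\overline{\xi_j}\xi_k)+\sum_j\Pi_{jj}|\xi_j|^2 .$$
Choose $T$ with $\E\min(|x|^2,T)\ge1-\delta/2$. Let $W$ be the right-hand side with $|\xi_j|^2$ replaced by $\min(|\xi_j|^2,T)$ in the last sum. Then $W\le|\Pi(\xi+a)|^2$ and $\E W\ge(1-\delta/2)S$. Each of the three random terms of $W$ is a sum of uncorrelated variables, and their variances are at most $4|\Pi a|^2$, $2d$ and $Td$ respectively. So $W$ has variance $O(S)$. Chebyshev's inequality gives $\P(W<(1-\delta)S)=O(1/S)$, and $S\ge d$.
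\end{proof}

\section{Approximate eigenvectors and the proof of Theorem \ref{onerow}}\label{eigen-sec}

The textbook proof that eigenvectors with distinct eigenvalues are independent tolerates small errors.

\begin{lemma}[Approximate eigenvectors are independent]\label{eigen}
Let $A$ be a square matrix, $K\ge1$ and $s,\tau>0$. Suppose that $w_1,\dots,w_h\in\C$ and unit vectors $u_1,\dots,u_h$ satisfy
$$s\le|w_j-w_l|\le K\quad(j\ne l),\qquad\|A-w_jI\|\le K,\qquad|(A-w_jI)u_j|\le\tau .$$
Then for all $c_1,\dots,c_h\in\C$,
$$\Big|\sum_jc_ju_j\Big|\ge\big((s/K)^{h-1}-h^2\tau\big)\max_j|c_j| .$$
\end{lemma}

\begin{proof}
Normalize so that $\max_j|c_j|=|c_k|=1$, and let $q(w):=\prod_{l\ne k}(w-w_l)$. In $q(A)u_j$, replace the factors $A-w_lI$ by the scalars $w_j-w_l$ one at a time. Each replacement changes that factor by $A-w_jI$, and all the factors commute. Hence
$$|q(A)u_j-q(w_j)u_j|\le hK^{h-1}\tau .$$
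Since $q(w_j)=0$ for $j\ne k$ and $|q(w_k)|\ge s^{h-1}$, we obtain
$$K^{h-1}\Big|\sum_jc_ju_j\Big|\ge\Big|q(A)\sum_jc_ju_j\Big|\ge s^{h-1}-h^2K^{h-1}\tau .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{onerow}]
Let the random row $\xi$ be the $i$-th. We use the notation $X$, $p$, $v$ for the matrix $N$, and put $D:=B(z,1/n)$. The number $V:=\max_{w\in D}|v(w)|$ is deterministic. For $w\in D$ we have $\|X-wI\|\le n^{5/2}+|w|\le n^3$, so \eqref{adj} gives $F\le n^6V^2$. In particular $V>0$.

We first choose the points $w_j$. The vector-valued polynomial $g(\zeta):=v(z+\zeta/n)$ has degree less than $n$ and norm at most $V$ on the unit disk. By Cauchy's formula its coefficients have norm at most $V$, so $|g'|\le n^2V$ on that disk. Start at a point of the disk where $|g|=V$, and take $h$ steps of length $n^{-3}$ along a diameter, staying in the disk. This gives deterministic points $w_1,\dots,w_h\in D$ with
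$$|w_j-w_l|\ge n^{-4}\quad(j\ne l),\qquad|v(w_j)|\ge(1-h/n)V\ge V/2 .$$
Put $u_j:=v(w_j)/|v(w_j)|$, and let $H$ be the span of $u_1,\dots,u_h$.

Call a value of $\xi$, with coordinates of modulus at most $n^2$, \emph{bad} if it makes $F<n^{-20h}\E F$. For a bad value, $|p|\le n^{3-10h}V$ on $D$, so by \eqref{adj}
\begin{equation}\label{approx}
|(X-w_jI)u_j|\le2n^{3-10h}\le n^{-9h}\qquad(1\le j\le h).
\end{equation}
If no value is bad, there is nothing to prove. Otherwise fix one bad value $\xi'$, with corresponding matrix $X'$. Lemma \ref{eigen}, with $A=X'$, $s=n^{-4}$, $K=n^3$ and $\tau=n^{-9h}$, shows that
$$\Big|\sum_jc_ju_j\Big|\ge n^{-7h}\max_j|c_j|\qquad\text{for all }c_1,\dots,c_h\in\C .$$
Thus $\dim H=h$, and each unit vector $u\in H$ is a combination of the $u_j$ with coefficients of modulus at most $n^{7h}$.

Now let $\xi$ be any bad value. Applying \eqref{approx} to both $X$ and $X'$ gives $|(X-X')u_j|\le2n^{-9h}$. The only possibly non-zero row of $X-X'$ is $n^{-1/2}(\xi-\xi')$. So for every unit vector $u\in H$,
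$$|\langle\xi-\xi',\overline u\rangle|=\sqrt n\,|(X-X')u|\le\sqrt n\cdot hn^{7h}\cdot2n^{-9h}\le\kappa/\sqrt n .$$
In other words $|\Pi(\xi-\xi')|\le\kappa/\sqrt n$, where $\Pi$ is the orthogonal projection onto the complex conjugate of $H$. This projection is deterministic and has rank $h$. By Lemma \ref{small} with $a=-\xi'$, the row $\xi$ is bad with probability at most $(1-\kappa)^h$.
\end{proof}

\section{Proof of Theorem \ref{lower}}\label{rows-sec}

The estimates so far concern one row, with all the others frozen. The next lemma shows that such estimates survive when some of the other rows are averaged out. For a function of independent variables $Y_1,\dots,Y_k$, we write $\P_i$ and $\E_i$ for probability and expectation in $Y_i$ alone.

\begin{lemma}[Averaging]\label{average}
Let $F=F(Y_1,\dots,Y_k)\ge0$ have finite mean, and put $M_i:=\E(F\mid Y_1,\dots,Y_i)$, so that $M_0=\E F$ and $M_k=F$. Let $t>0$, and suppose that for some $i$ we have $\P_i(F<t\,\E_iF)\le q$ for all values of the other variables. Then for $0<\delta<1$,
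$$\P\big(M_i<(1-\delta)\,t\,M_{i-1}\mid Y_1,\dots,Y_{i-1}\big)\le q/\delta .$$
\end{lemma}

\begin{proof}
Freeze $Y_1,\dots,Y_{i-1}$. The variable $G:=\E_iF$ is independent of $Y_i$ and has mean $M_{i-1}$. Let $W:=\E(G\,\I(F<tG)\mid Y_i)$. The hypothesis gives $\E W\le qM_{i-1}$, while the inequality $F\ge tG-tG\,\I(F<tG)$ gives $M_i\ge t(M_{i-1}-W)$. The event in question therefore implies $W>\delta M_{i-1}$, and Markov's inequality applies. (If $M_{i-1}=0$, the event is empty.)
\end{proof}

Fix $z$ and $\eps$, and put $m:=n-h$. Let $R_1,\dots,R_n$ be the rows of $X-zI$, and let $d_i$ be the distance from $R_i$ to the span of $R_1,\dots,R_{i-1}$. Let
$$Z:=\det\big(\langle R_i,R_j\rangle\big)_{1\le i,j\le m}$$
be the squared volume spanned by the first $m$ rows. Since volume is base times height,
\begin{equation}\label{height}
Z=\prod_{i\le m}d_i^2,\qquad|p(z)|^2=Z\prod_{i>m}d_i^2 .
\end{equation}
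Set $F:=\max_{w\in B(z,1/n)}|p(w)|^2$. We prove two estimates.

\begin{lemma}[The first $n-h$ rows]\label{first}
With probability $1-O(n^{-2})$, we have $Z\ge e^{n(2U(z)-\eps)}$.
\end{lemma}

\begin{lemma}[The last $h$ rows]\label{last}
With probability $1-O(n^{-2})$, we have $F\ge n^{-21h^2}Z$.
\end{lemma}

As $h^2\log n=o(n)$, together they give $F>e^{2n(U(z)-\eps)}$ with probability $1-O(n^{-2})$. This is Theorem \ref{lower}.

\begin{proof}[Proof of Lemma \ref{first}]
We have $d_i\le|R_i|$ and $\E|R_i|^2=1+|z|^2$. So \eqref{height} and the independence of the rows show that $\E Z$ is finite and that $\E|p(z)|^2\le(1+|z|^2)^h\,\E Z$. By Lemma \ref{second},
\begin{equation}\label{meanZ}
\E Z\ge e^{2nU(z)-o(n)} .
\end{equation}

Define $\delta$ by $(1-\delta)^2=e^{-\eps/2}$. Regard $Z$ as a function of the $i$-th row $\xi$ of $N_n$, where $i\le m$, with the other rows frozen. It is then a non-negative constant times $|\Pi(\xi+a)|^2$, where $a=-\sqrt n\,ze_i$ and $\Pi$ projects onto the orthogonal complement of the $R_j$ with $j\le m$, $j\ne i$. The rank of $\Pi$ exceeds $h$, and $\E_i|\Pi(\xi+a)|^2\le n(1+|z|^2)$. Lemmas \ref{tail} and \ref{small} therefore give, for large $n$,
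$$\P_i\big(Z<(1-\delta)\E_iZ\big)=O(1/h),\qquad\P_i\big(Z<n^{-3}\E_iZ\big)\le(1-\kappa)^h .$$

Let $M_i:=\E(Z\mid R_1,\dots,R_i)$, and call step $i$ \emph{poor} if $M_i<(1-\delta)^2M_{i-1}$. By the first bound and Lemma \ref{average}, each step is poor with probability at most $C/h$ given the earlier rows, for some constant $C$. With $k:=\lceil n^{3/4}\rceil$, the probability of having at least $k$ poor steps is thus at most
$$\binom nk\Big(\frac Ch\Big)^k\le\Big(\frac{eCn}{kh}\Big)^k\le2^{-k}.$$
By the second bound and Lemma \ref{average}, with probability at least $1-2n(1-\kappa)^h$ every step satisfies $M_i\ge M_{i-1}/(2n^3)$. Hence, with probability $1-O(n^{-2})$,
$$Z=M_m\ge(1-\delta)^{2n}(2n^3)^{-k}M_0=e^{-\eps n/2-o(n)}\,\E Z .$$
The lemma now follows from \eqref{meanZ}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{last}]
By Chebyshev's inequality, all entries of $N_n$ have modulus at most $n^2$ with probability at least $1-n^{-2}$. Condition on this event and on the first $m$ rows, and write $\P'$, $\E'$ for the resulting probability and expectation. Now $Z$ is a constant, and the entries in the last $h$ rows of $N_n$ are independent and $\kappa$-spread.

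Theorem \ref{onerow} verifies the hypothesis of Lemma \ref{average} for $F$ and each of these $h$ rows, with $t=n^{-20h}$ and $q=(1-\kappa)^h$. Taking $\delta=1/2$ and a union bound over the $h$ steps, we get
$$\P'\big(F<(2n^{20h})^{-h}\,\E'F\big)\le2h(1-\kappa)^h=O(n^{-2}).$$

It remains to bound $\E'F$ from below. The span of $R_1,\dots,R_{i-1}$ is a proper subspace. So for $i>m$, Lemma \ref{small} shows that $d_i>\kappa/n$ with probability at least $\kappa$, given the earlier rows. By \eqref{height},
$$\E'F\ge\E'|p(z)|^2\ge(\kappa^3/n^2)^hZ .$$
Since $(2n^{20h})^{-h}(\kappa^3/n^2)^h\ge n^{-21h^2}$ for large $n$, the proof is complete.
\end{proof}

\section{Proof of the circular law}\label{circular-sec}

Let
$$U_n(w):=\frac1n\log|p(w)|=\frac1n\sum_{k=1}^n\log|\lambda_k-w| .$$
This function is locally integrable and subharmonic: its average over a disk is at least its value at the center. We show that almost surely $U_n\to U$ in $L^1_{\mathrm{loc}}(\C)$.

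Fix $R,\eps>0$. By Lemma \ref{second},
$$\E\sum_{n\ge1}\int_{B(0,R)}e^{2n(U_n-U-\eps)}\le\sum_{n\ge1}3\pi R^2n\,e^{-2n\eps}<\infty ,$$
so these integrals tend to zero almost surely. Write $t_+:=\max(t,0)$, and note that $t_+\le\eps+e^{2n(t-\eps)}$. Letting $\eps\to0$ and $R\to\infty$ along sequences, we find that almost surely
\begin{equation}\label{up}
\int_{B(0,R)}(U_n-U)_+\to0\qquad\text{for every }R .
\end{equation}
By Theorem \ref{lower} and the Borel--Cantelli lemma, almost surely we also have
\begin{equation}\label{down}
\liminf_{n\to\infty}\ \max_{B(z,1/n)}U_n\ge U(z)\qquad\text{for every $z$ with rational coordinates.}
\end{equation}
Fix an outcome for which \eqref{up} and \eqref{down} hold. The rest of the argument is deterministic.

Let $z$ have rational coordinates, and let $0<r<1$. Choose $w_n\in B(z,1/n)$ attaining the maximum in \eqref{down}. For large $n$, the disk $D_n:=B(w_n,2r)$ contains $B(z,r)$. Since $U$ is $1$-Lipschitz and $U_n$ is subharmonic,
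$$\int_{D_n}(U-U_n)\le4\pi r^2\Big(U(z)+2r+\frac1n-U_n(w_n)\Big)\le8\pi r^3+o(1).$$
The identity $|t|=2t_+-t$ and \eqref{up} then give
$$\int_{B(z,r)}|U_n-U|\le2\int_{D_n}(U_n-U)_++\int_{D_n}(U-U_n)\le8\pi r^3+o(1).$$
The disk $B(0,R)$ can be covered by $C_Rr^{-2}$ such disks $B(z,r)$, with $C_R$ independent of $r$. Hence
$$\limsup_{n\to\infty}\int_{B(0,R)}|U_n-U|\le8\pi C_Rr .$$
Letting $r\to0$ proves that $U_n\to U$ in $L^1_{\mathrm{loc}}(\C)$.

For every smooth compactly supported $f$, it follows that
$$\int f\,d\mu_n=\frac1{2\pi}\int_\C U_n\,\Delta f\longrightarrow\frac1{2\pi}\int_\C U\,\Delta f=\int f\,d\mu_\infty .$$
All these measures have total mass one, so $\mu_n\to\mu_\infty$ weakly. Since $\mu_\infty$ gives no mass to lines, $\mu_n(s,t)\to\mu_\infty(s,t)$ for all $s,t\in[-\infty,\infty]$. Applying this on a fine finite grid and using monotonicity in $s$ and $t$, we see that the convergence is uniform. This proves Theorem \ref{circular}. \qed

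\section{Entries with different distributions}\label{extension-sec}

\begin{theorem}
The conclusion of Theorem \ref{circular} holds, with $\sigma=1$, if the entries of each $N_n$ are independent with mean zero and variance one, and the squared moduli of all the entries of all the $N_n$ form a uniformly integrable family.
\end{theorem}

\begin{proof}
Beyond the mean and the variance, the common law of the entries was used only to choose $T$ in Lemma \ref{tail} and $\kappa$ in Section \ref{disk-sec}. Uniform integrability supplies a single $T$ for all entries.

To choose $\kappa$, let $y$ be an entry and $y'$ an independent copy. The variables $|y-y'|^2$ have mean $2$ and are again uniformly integrable. If a disk of radius $\kappa$ contained $y$ with probability greater than $1-2\kappa$, then $|y-y'|\le2\kappa$ would hold outside an event of probability $4\kappa$. For small enough $\kappa$, this is impossible for every entry. Conditioning on $|y|\le n^2$ multiplies probabilities by at most $(1-n^{-4})^{-1}$. So the entries are $\kappa$-spread, and for large $n$ the conditioned entries are too.
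\end{proof}

\begin{thebibliography}{99}

\bibitem{Bai} Z. D. Bai, \emph{Circular law}, Ann. Probab. \textbf{25} (1997), 494--529.

\bibitem{BH} Z. D. Bai and J. Hu, \emph{A revisit of the circular law}, arXiv:2408.13490.

\bibitem{BC} C. Bordenave and D. Chafa\"{\i}, \emph{Around the circular law}, Probab. Surv. \textbf{9} (2012), 1--89.

\bibitem{BCG} C. Bordenave, D. Chafa\"{\i} and D. Garc\'{\i}a-Zelada, \emph{Convergence of the spectral radius of a random matrix through its characteristic polynomial}, Probab. Theory Related Fields \textbf{182} (2022), 1163--1181.

\bibitem{CV} K. Costello and V. Vu, \emph{Concentration of random determinants and permanent estimators}, SIAM J. Discrete Math. \textbf{23} (2009), 1356--1371.

\bibitem{FRZ} S. Friedland, B. Rider and O. Zeitouni, \emph{Concentration of permanent estimators for certain large matrices}, Ann. Appl. Probab. \textbf{14} (2004), 1559--1576.

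\bibitem{Gin} J. Ginibre, \emph{Statistical ensembles of complex, quaternion, and real matrices}, J. Math. Phys. \textbf{6} (1965), 440--449.

\bibitem{Gir} V. L. Girko, \emph{Circular law}, Theory Probab. Appl. \textbf{29} (1985), 694--706.

\bibitem{GT} F. G\"otze and A. Tikhomirov, \emph{The circular law for random matrices}, Ann. Probab. \textbf{38} (2010), 1444--1491.

\bibitem{HS} Y. Han and Z. Song, \emph{A new second-moment method for spectral measures of inhomogeneous non-Hermitian random matrices}, arXiv:2611.25547.

\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem{Jain} V. Jain, \emph{The strong circular law: a combinatorial view}, arXiv:1904.11108.

\bibitem{Meh} M. L. Mehta, \emph{Random Matrices and the Statistical Theory of Energy Levels}, Academic Press, 1967.

\bibitem{Odl} A. M. Odlyzko, \emph{On subspaces spanned by random selections of $\pm1$ vectors}, J. Combin. Theory Ser. A \textbf{47} (1988), 124--133.

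\bibitem{PZ} G. Pan and W. Zhou, \emph{Circular law, extreme singular values and potential theory}, J. Multivariate Anal. \textbf{101} (2010), 645--656.

\bibitem{SSS} A. Sah, J. Sahasrabudhe and M. Sawhney, \emph{The sparse circular law, revisited}, arXiv:2310.17600.

\bibitem{SZ} B. Shiffman and S. Zelditch, \emph{Distribution of zeros of random and quantum chaotic sections of positive line bundles}, Comm. Math. Phys. \textbf{200} (1999), 661--683.

\bibitem{TV06} T. Tao and V. Vu, \emph{On random $\pm1$ matrices: singularity and determinant}, Random Structures Algorithms \textbf{28} (2006), 1--23.

\bibitem{TV08} T. Tao and V. Vu, \emph{Random matrices: the circular law}, Commun. Contemp. Math. \textbf{10} (2008), 261--307; arXiv:0708.2895.

\bibitem{TV10} T. Tao and V. Vu, \emph{Random matrices: universality of ESDs and the circular law}, with an appendix by M. Krishnapur, Ann. Probab. \textbf{38} (2010), 2023--2065.

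\end{thebibliography}

\end{document}
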